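\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\lo}{\underline{u}}
\newcommand{\up}{\overline{u}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\divo}{\operatorname{div}}
\newcommand{\trace}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Motion by crystalline curvature]{The level set crystalline flow is motion by crystalline curvature}
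\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that almost every level set of a level set crystalline mean curvature
flow carries a Cahn--Hoffman vector field and a square integrable crystalline
curvature, moves by this curvature in the sense of distributions, and satisfies
Brakke's inequality with unit density. The result holds in every dimension, for
every convex anisotropy, for every positive continuous mobility and a class of
nonlinear laws, and for all Lipschitz initial functions that are constant
outside a ball.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the crystalline mean curvature flow of S.~B.~Angenent and M.~E.~Gurtin
\cite{AG} and J.~Taylor \cite{T}, the boundary of a crystal moves by the first
variation of a surface energy whose density is convex but not differentiable.
There are now two theories that provide a unique global evolution in every
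dimension. One is the viscosity theory of Y.~Giga and N.~Po\v{z}\'ar
\cite{GP1,GP2}. The other is the distance function theory of A.~Chambolle,
M.~Morini, M.~Novaga and M.~Ponsiglione \cite{CMP,CMNP1,CMNP2}. Both rest on the
comparison principle. The first evaluates the curvature on test functions and
the second on parallel sets, so that neither assigns a curvature to the evolving
surface itself. It has therefore remained open whether the surfaces constructed
in this way have a crystalline curvature at all, and whether they move by it.

In this paper we answer both questions affirmatively for almost every level set,
globally in time and through all singularities. No smoothness, strict convexity
or symmetry of the energy density is assumed.

Let us describe the problem. An \emph{anisotropy} is a convex, positively
one-homogeneous function $\gamma$ on $\R^n$, $n\ge2$, that is positive away from
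the origin. It is \emph{crystalline} if it is piecewise linear, and
\emph{regular} if $\gamma^2$ is smooth with positive definite Hessian in
$\R^n\setminus\{0\}$. The surface energy of a set $E$ with outer unit normal
$\nu$ is
\[
I_\gamma(E)=\int_{\partial^*E}\gamma(\nu)\,d\Ha^{n-1}.
\]
Formally, the curvature of $\partial E$ is
$\kappa_\gamma=-\divo_{\partial E}\xi$, where $\xi$ is a \emph{Cahn--Hoffman
vector field}, that is, a selection of the subdifferential
$\partial\gamma(\nu)$. Such a selection is not unique. On a general surface there
may be none whose divergence is a function. We consider the law
\begin{equation}\label{law}
V=f(\nu,\kappa_\gamma)
\end{equation}
for the outer normal velocity $V$. We assume that $f\in C(S^{n-1}\times\R)$ and
that, for some $c,C>0$ and all $\nu$, $\lambda$,
\begin{itemize}
\item[(F1)] $\lambda\mapsto f(\nu,\lambda)$ is strictly increasing;
\item[(F2)] $\lambda f(\nu,\lambda)\ge c\lambda^2-C$ and
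$|f(\nu,\lambda)|\le C(1+|\lambda|)$;
\item[(F3)] $|f(\nu,s\lambda)-sf(\nu,\lambda)|\le C(s-1)$ for $1\le s\le2$.
\end{itemize}
The main example is $V=m(\nu)(\kappa_\gamma+b)$ with a constant driving force $b$
and any positive continuous mobility $m$. It includes $V=\kappa_\gamma$ and
$V=\gamma\kappa_\gamma$. A nonlinear example is
$V=m(\nu)(\kappa_\gamma+\arctan\kappa_\gamma)$.

Asking all the sets $\{u(\cdot,t)<\ell\}$ to move by \eqref{law} leads to the
level set equation
\begin{equation}\label{P}
u_t=F\big(\nabla u,\divo\partial\gamma(\nabla u)\big),\qquad
F(p,\Lambda):=-|p|\,f\big(p/|p|,-\Lambda\big),
\end{equation}
where $F(0,\Lambda):=0$. Throughout, the initial function $u_0$ is Lipschitz
and constant outside a ball. For a regular anisotropy, \eqref{P} has a unique
viscosity solution with initial data $u_0$ \cite{CGG,G}.

\begin{definition}\label{def:ls}
A \emph{level set solution} of \eqref{P} is a locally uniform limit in
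$\R^n\times[0,\infty)$ of the viscosity solutions with initial data $u_0$ for a
sequence of regular anisotropies $\gamma_k$ that converges to $\gamma$ uniformly
on $S^{n-1}$.
\end{definition}

Level set solutions always exist (Lemma~\ref{le:bounds}). If $\gamma$ is
crystalline, there is exactly one, and it is the viscosity solution of Giga and
Po\v{z}\'ar; see \cite[Theorem~1.2]{GP1} for $n=3$ and \cite{GP2} for general
$n$. If $\gamma$ and $m$ are norms and $f=m(\nu)(\lambda+b)$, there is again
exactly one, and it is the solution of \cite{CMNP1,CMNP2}. Our theorems apply to
every level set solution, and the proofs do not use uniqueness.

We next say what it means for a single surface to move by \eqref{law}. Let
$\{E(t)\}_{t\ge0}$ be a measurable family of sets whose boundaries are bounded,
locally uniformly in $t$. Suppose that $I_\gamma(E(0))<\infty$ and that
$t\mapsto I_\gamma(E(t))$ is integrable on bounded intervals. We write
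$d\mu=d\Ha^{n-1}\llcorner\partial^*E(t)\,dt$.

\begin{definition}\label{def:weak}
The family $\{E(t)\}$ \emph{moves by \eqref{law} in the weak sense} if there are
$V,\kappa\in L^2_\loc(\R^n\times[0,\infty);\mu)$ and a measurable vector field
$\xi$ with the following properties.
\begin{enumerate}
\item[(i)] \emph{(Velocity)} For all $\zeta\in C^1_c(\R^n\times[0,\infty))$,
\[
\int_{E(0)}\zeta(\cdot,0)\,dx+\int_0^\infty\!\!\int_{E(t)}\zeta_t\,dx\,dt
+\int V\zeta\,d\mu=0 .
\]
\item[(ii)] \emph{(Curvature)} We have $\xi\in\partial\gamma(\nu)$ $\mu$-a.e.,
and for all $X\in C^1_c(\R^n\times(0,\infty);\R^n)$,
\[
\int\big(\gamma(\nu)\divo X-\nu\cdot(\nabla X)\xi\big)\,d\mu
=-\int\kappa\,X\cdot\nu\,d\mu .
\]
\item[(iii)] \emph{(Motion law)} We have $V=f(\nu,\kappa)$ $\mu$-a.e.
\item[(iv)] \emph{(Brakke's inequality)} For all nonnegative
$\zeta\in C^1_c(\R^n\times[0,\infty))$,
\[
\int_{\partial^*E(0)}\gamma(\nu)\zeta(\cdot,0)\,d\Ha^{n-1}
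+\int\big(\gamma(\nu)\zeta_t+V\xi\cdot\nabla\zeta-\kappa V\zeta\big)\,d\mu\ge0 .
\]
\end{enumerate}
\end{definition}

Here $(\nabla X)\xi$ is the derivative of $X$ in the direction $\xi$. Condition
(ii) is the weak form of $\kappa=-\divo_{\partial E}\xi$. It says that $-\kappa$
is a subgradient of the first variation of $I_\gamma$, in the spirit of
\cite{BNP}. For smooth $\gamma$, conditions (i)--(iii) define a $BV$ solution in
the sense of \cite{LS}, and (iv) makes it a unit density flow in the sense of
\cite{B}. Test functions that depend only on time give the sharp energy
inequality
\[
I_\gamma(E(t))+\int_{\R^n\times(0,t)}\kappa V\,d\mu\le I_\gamma(E(0))
\qquad\text{for a.e. }t>0 .
\]

\begin{theorem}[Motion by crystalline curvature]\label{th:main}
Let $\gamma$ be any anisotropy on $\R^n$, let $f$ satisfy \textup{(F1)--(F3)},
and let $u$ be a level set solution of \eqref{P}. Then for almost every
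$\ell\in\R$ the sets $E_\ell(t):=\{u(\cdot,t)<\ell\}$ move by \eqref{law} in the
weak sense.
\end{theorem}

We obtain this by slicing the following statement about the function $u$.

\begin{theorem}[Cahn--Hoffman field of the solution]\label{th:pde}
Under the same assumptions $u$ is locally Lipschitz in $\R^n\times(0,\infty)$.
There are a bounded measurable vector field $\xi$ and a measurable function
$\Lambda$ such that
\begin{equation}\label{pointwise}
\xi\in\partial\gamma(\nabla u),\qquad u_t=F(\nabla u,\Lambda)\qquad\text{a.e.},
\end{equation}
such that $|\nabla u|\Lambda^2\in L^1(\R^n\times(0,T))$ for every $T>0$, and such
that, in the sense of distributions in $\R^n\times(0,\infty)$,
\begin{align}
\partial_i\,\gamma(\nabla u)-\divo(\xi\,\partial_iu)&=-\Lambda\,\partial_iu,
\qquad i=1,\dots,n,\label{stress}\\
\partial_t\,\gamma(\nabla u)-\divo(\xi\,u_t)&\le-\Lambda\,u_t .\label{brakke}
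\end{align}
Moreover, $\E(t):=\int_{\R^n}\gamma(\nabla u(x,t))\,dx$ satisfies
\begin{equation}\label{energy}
\E(t_2)+\int_{t_1}^{t_2}\!\!\int_{\R^n}\Lambda u_t\,dx\,dt\le\E(t_1),
\qquad 0\le t_1<t_2 .
\end{equation}
\end{theorem}

Taking for $u_0$ a truncated signed distance function, we see that for any
bounded open set almost every small parallel set generates a global weak
solution. For star-shaped crystals, such as convex bodies and many nonconvex
polyhedra, no perturbation is needed.

\begin{corollary}\label{co:star}
Let $f=m(\nu)\lambda$ and let $D_0=\{\varrho<1\}$, where $\varrho$ is Lipschitz,
positively one-homogeneous and positive away from the origin. If $u$ is a level
set solution with $u_0=\min\{\varrho,2\}$, then the flow $E_1(t)$ of $D_0$ moves
by \eqref{law} in the weak sense.
\end{corollary}

In \cite{GP1} the curvature of a test function is selected by minimizing a norm
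over all Cahn--Hoffman fields. The curvature $\Lambda$ of the solution obeys a
corresponding minimality principle.

\begin{corollary}\label{co:minimal}
For almost every $t>0$ the following holds. If $z\in L^\infty(\R^n;\R^n)$,
$z\in\partial\gamma(\nabla u(\cdot,t))$ a.e.\ and $\divo z\in L^1_\loc$, then
$\int\Lambda u_t\,dx\le\int u_t\divo z\,dx$ at time $t$. In particular, if
$f=m(\nu)\lambda$ and $m$ is extended one-homogeneously, then
\[
\int_{\R^n}m(\nabla u)\Lambda^2\,dx\le\int_{\R^n}m(\nabla u)(\divo z)^2\,dx .
\]
\end{corollary}

Let us compare these results with earlier work. For crystalline energies,
F.~Almgren and J.~Taylor \cite{AT} showed that the flat flow of \cite{ATW} moves
polygonal curves by crystalline curvature. For convex sets and
$V=\gamma\kappa_\gamma$, regular solutions were constructed in \cite{BCCN}. For
the isotropic flow $V=\kappa$ with suitably prepared initial functions,
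L.~C.~Evans and J.~Spruck \cite{ES} proved that almost every level set is a unit
density Brakke flow, and A.~Ullrich and T.~Laux \cite{UL} proved that it is a
$BV$ solution. Y.~Tonegawa \cite{To} extended \cite{ES} to smooth anisotropies.

The closest result is the recent work of C.~A.~Antonini, A.~De~Rosa, M.~Morini
and S.~Stuvard \cite{ADMS}. They consider $V=m(\nu)\kappa_\gamma$ for norms
$\gamma$, $m$ and any initial set of finite perimeter that does not fatten. For
arbitrary norms they obtain a velocity and an energy balance, in which no
curvature appears. They identify the curvature, and obtain a $BV$ and Brakke
flow, when $\gamma$ is $C^1$ and strictly convex. Theorem~\ref{th:main} removes
these two assumptions, and with them the convexity of the mobility and the
linearity of the law. In exchange it concerns almost every level, as
\cite{ES,To,UL} do.

\begin{remark}
We make no claim about the exceptional levels or about equality in Brakke's
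inequality. Nor do we claim that $\kappa$ is minimal among all pairs
$(\xi,\kappa)$ that satisfy Definition~\ref{def:weak}(ii). Assumption (F3) is
used only to show that $u$ is locally Lipschitz in time for $t>0$. Both theorems
hold under (F1) and (F2) for any level set solution with this property.
\end{remark}

\subsection*{Interposed solutions and the contribution of this paper}

For the approximating solutions $u_k$, formula \eqref{stress} is formally an
identity. To pass to the limit we must identify the limits of
$\nabla u_k\otimes\nabla\gamma_k(\nabla u_k)$ and of the nonlinear function $F$.
When $\gamma$ is strictly convex, convergence of the energies forces the normals
to converge, and this is how the smooth theory proceeds. When $\gamma$ is
crystalline, a fine staircase has the same energy as the plane that it
approximates. Convergence of the energies then gives no control of the normals.
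Furthermore, $\nabla\gamma_k$ is very sensitive to their oscillation, and a
staircase moves with a different mobility from the plane.

We do not try to prove that $\nabla u_k$ converges. We construct a different
approximation of $u$, for which this can be proved. The sup-convolution of a
regularized solution with parameter $\delta$ has a lower bound on its curvature,
and the inf-convolution has an upper bound. After vertical shifts of order
$\delta$ they lie below and above $u$, respectively. Between them we solve a
parabolic double obstacle problem for an anisotropic total variation flow with a
viscosity of order $\delta$. Its solution $w$ satisfies the first variation
identities exactly. The bounds on the curvature of the obstacles control the
force that they exert on $w$, and we can tune the problem so that this force is
negligible in the first variation.

The main step is the strong convergence of $\nabla w$,
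Proposition~\ref{pr:strong}. Near critical points of $u$ the contact force is not
even bounded in $L^1$ a priori. However, when the equation is tested with a
truncated difference quotient at a scale below $\delta$, the contribution of
these points has a favorable sign. What remains is controlled by second
differences of the obstacles, which are small by the differentiability of $u$
almost everywhere. In particular we never need the $L^1$ bound on the curvature
on which \cite{ES,UL} are based. This is why arbitrary Lipschitz initial
functions are allowed.

Several ingredients are classical. Passing from viscosity to distributional
inequalities by sup-convolution goes back to H.~Ishii \cite{Is}. Placing a
regular object between two regularized barriers is in the spirit of
T.~Ilmanen's interposition lemma \cite{Il}. The bound on the contact force is a
Lewy--Stampacchia inequality \cite{KS}. The time regularity comes from a scaling
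argument of the type used in \cite{BC}, and the slicing into level sets follows
\cite{ES,UL}.

\subsection*{Outline}

Section~\ref{sec:ls} contains the a priori bounds for level set solutions and a
nondegenerate regularization. We construct the obstacles in
Section~\ref{sec:obstacles} and solve the obstacle problem in
Section~\ref{sec:problem}. The strong convergence of the gradients is proved in
Section~\ref{sec:strong}. In Section~\ref{sec:CH} we pass to the limit and prove
Theorem~\ref{th:pde}. Theorem~\ref{th:main} and the corollaries follow in
Section~\ref{sec:levels}.

\section{Level set solutions}\label{sec:ls}

We write $\nabla$ for the gradient in $x$ and $D=(\nabla,\partial_t)$ for the
gradient in space-time, and $s^\pm=\max\{\pm s,0\}$. Let $L_0$ be the Lipschitz
constant of $u_0$, and let $u_0=c_0$ outside $B_{R_0}$.

We use the following facts about \eqref{P} with a regular anisotropy
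\cite{CGG,G}. The comparison principle holds for bounded sub- and supersolutions
that are periodic or constant outside a ball, and for a bounded uniformly
continuous solution and a uniformly continuous barrier. If $u$ is a solution and
$\vartheta$ is continuous and nondecreasing, then $\vartheta\circ u$ is a
solution. Finally, at a point where the gradient of a test function vanishes, it
is enough to consider test functions whose spatial Hessian vanishes as well
\cite{BG}.

\subsection{A priori bounds}

\begin{lemma}\label{le:bounds}
Let $\gamma_k\to\gamma$ be regular anisotropies and let $u_k$ be the
corresponding viscosity solutions with initial data $u_0$. For every $T>0$ there
is $C$, independent of $k$, such that in $\R^n\times[0,T]$
\begin{enumerate}
\item[(a)] $|\nabla u_k|\le L_0$, and $u_k=c_0$ for $|x|\ge R_0+Ct$;
\item[(b)] $|u_k(x,t)-u_k(x,s)|\le C|t-s|^{1/2}$;
\item[(c)] $|\partial_tu_k|\le C/t$.
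\end{enumerate}
Consequently level set solutions exist, and they satisfy \textup{(a)--(c)}.
\end{lemma}

\begin{proof}
For (a), compare $u_k$ with its translates and with the functions
$c_0\pm L_0(R_0+Ct-e\cdot x)^+$, where $|e|=1$ and $C=\max|f(\cdot,0)|$.

For (b), let $\gamma_k^\circ$ be the polar of $\gamma_k$ and put
$\psi(x)=\gamma_k^\circ(x-x_0)$. Then
$\divo\nabla\gamma_k(\nabla\psi)=(n-1)/\psi$. By (F2) there are $A,B$,
independent of $k$ and $\rho>0$, such that
\[
u_k(x_0,s)+A\sqrt{\rho^2+\psi(x)^2}+B(1+\rho^{-1})(t-s)
\]
is a supersolution that lies above $u_k$ at time $s$. A lower barrier is built in
the same way from $\gamma_k^\circ(x_0-x)$. We take $\rho=|t-s|^{1/2}$.

For (c), let $1<s\le2$ and $v(x,t)=u_k(sx,s^2t)$. Then $v$ solves \eqref{P} with
$sF(p,\Lambda/s)$ in place of $F(p,\Lambda)$. By (F3) these two functions differ
by at most $C(s-1)|p|$. Since $|\nabla v|\le2L_0$, the functions
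$v\mp2CL_0(s-1)t$ are a subsolution and a supersolution of the original equation.
Also $|v(\cdot,0)-u_0|\le L_0R_0(s-1)$. Hence $|v-u_k|\le C(s-1)$ for $t\le T$.
Together with (a) this gives $|u_k(x,s^2t)-u_k(x,t)|\le C(s-1)$, which implies
(c).

The last assertion follows from the Arzel\`a--Ascoli theorem.
\end{proof}

From now on we fix a level set solution $u$ and a time $T$. We choose a flat
torus $\T$ whose period cell contains the closed ball of radius $R_0+CT$ in its
interior, and regard $u$ and $u_k$ as functions on $\T\times[0,T]$.

\subsection{Regularized problems}

The next lemma removes the singularity of the equation at $\nabla u=0$.

\begin{lemma}\label{le:reg}
For every $\delta\in(0,1)$ there are $\sigma=\sigma(\delta)\in(0,\delta)$, a
smooth convex function $\Phi_\delta$ on $\R^n$ with bounded Hessian, and a
continuous viscosity solution $v_\delta$ on $\T\times[0,T]$ of
\begin{equation}\label{reg}
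v_t=F(\nabla v,\mathcal Lv)+\sigma\mathcal Lv,\qquad
\mathcal Lv:=\trace\big[\nabla^2\Phi_\delta(\nabla v)\nabla^2v\big],
\end{equation}
such that, with $C$ depending only on $\gamma$,
\[
|\Phi_\delta(p)-\gamma(p)|\le\delta(1+|p|),\qquad|\nabla\Phi_\delta|\le C,\qquad
|v_\delta-u|\le\delta^2 .
\]
\end{lemma}

\begin{proof}
Fix $k$ with $|\gamma_k-\gamma|\le\delta|p|$ and $|u_k-u|\le\delta^2/2$. Let
$\Phi^\sigma$ be the mollification of $\gamma_k$ at scale $\sigma$, so that
$|\nabla^2\Phi^\sigma(p)|\le C_k/(|p|+\sigma)$. The right-hand side of
\eqref{reg} with $\Phi^\sigma$ is a continuous, degenerate elliptic function
$\mathcal F^\sigma(p,A)$ of $p=\nabla v$ and $A=\nabla^2v$. By (F2),
\begin{equation}\label{Fsigma}
|\mathcal F^\sigma(p,A)|\le C_k(|p|+\sigma+|A|).
\end{equation}
Thus there is a unique periodic viscosity solution $v^\sigma$ with initial data
$u_0$ \cite{CIL}. The barriers
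$u_0(x_0)\pm\big(L_0\sqrt{\rho^2+|x-x_0|^2}+C_k(1+\rho^{-1})t\big)$ show that the
$v^\sigma$ are bounded and attain the initial data uniformly in $\sigma$.

As $\sigma\to0$, $\mathcal F^\sigma$ converges to the operator of \eqref{P} with
anisotropy $\gamma_k$, locally uniformly in $\{p\ne0\}$. By \eqref{Fsigma} it
tends to $0$ as $(\sigma,p,A)\to0$. Hence the half-relaxed limits of $v^\sigma$
are a subsolution and a supersolution of \eqref{P} for $\gamma_k$. By comparison
$v^\sigma\to u_k$ uniformly, and it suffices to take $\sigma$ small.
\end{proof}

\subsection{The curvature determined by the velocity}

Let $\sigma\ge0$ and $|p|+\sigma>0$. By (F1) and (F2), for each $q\in\R$ the
equation $F(p,\Lambda)+\sigma\Lambda=q$ has a unique solution
$\Lambda=G^\sigma(p,q)$, and it depends continuously on $(\sigma,p,q)$. By (F2)
there is $C_0\ge1$ such that $G=G^\sigma(p,q)$ satisfies
\begin{gather}
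|q|\le C_0(|p|+\sigma)(1+|G|),\qquad
|G|\le C_0\Big(1+\frac{|q|}{|p|+\sigma}\Big),\label{G1}\\
qG>0\quad\text{whenever }|G|>C_0 .\label{G2}
\end{gather}
In particular $G^\sigma(p,q)\to\pm\infty$ if $(\sigma,p)\to0$ and $q$ tends to a
number $q_0$ with $\pm q_0>0$. At the points where $u$ is differentiable we define
\begin{equation}\label{Lambda}
\Lambda:=
\begin{cases}
G^0(\nabla u,u_t)&\text{if }\nabla u\ne0,\\
\pm\infty&\text{if }\nabla u=0,\ \pm u_t>0,\\
0&\text{if }Du=0 .
\end{cases}
\end{equation}
We will see that the second case occurs only on a null set. At this stage
$\Lambda$ is merely the curvature that the velocity of $u$ calls for. Our task is
to show that it is the curvature of $u$.

\section{Construction of the obstacles}\label{sec:obstacles}

Fix $0<t_1<t_2<T$ and put $Q=\T\times(t_1,t_2)$. In what follows, $\delta\to0$
along a sequence, and we often omit $\delta$ from the notation.

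\begin{lemma}\label{le:obstacles}
There are constants $C,L$ and, for all small $\delta$, Lipschitz functions
$\lo,\up$ on $\overline Q$ with the following properties.
\begin{enumerate}
\item[(a)] $u-C\delta\le\lo<u<\up\le u+C\delta$.
\item[(b)] $|Du|,|D\lo|,|D\up|\le L$ and $|\nabla\lo|,|\nabla\up|\le2L_0+1$.
Moreover, $D\lo\to Du$ and $D\up\to Du$ a.e.\ in $Q$ as $\delta\to0$.
\item[(c)] $D^2\lo\ge-\delta^{-1}I$ and $D^2\up\le\delta^{-1}I$ in the sense of
distributions.
\item[(d)] In the sense of distributions,
\[
\divo\nabla\Phi_\delta(\nabla\lo)\ge a_\delta:=G^\sigma(D\lo),\qquad
\divo\nabla\Phi_\delta(\nabla\up)\le b_\delta:=G^\sigma(D\up).
\]
\end{enumerate}
In particular, $a_\delta\to\Lambda$ and $b_\delta\to\Lambda$ a.e.\ in
$Q\cap\{Du\ne0\}$.
\end{lemma}

\begin{proof}
Let $L_1\ge L_0$ be a Lipschitz constant of $u$ on $\T\times[t_1/2,T]$. For
$P\in\overline Q$ set
\[
\lo(P):=\max_{Y\in\R^n\times[0,T]}\Big(v_\delta(Y)-\frac{|Y-P|^2}{2\delta}\Big)
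-(L_1^2+1)\delta .
\]
Define $\up$ symmetrically by inf-convolution. We only discuss $\lo$. Property
(c) is immediate.

Since $v_\delta$ is bounded, any maximizer $Y$ satisfies $|Y-P|\le C\sqrt\delta$.
For small $\delta$ it therefore lies in $\R^n\times(t_1/2,T)$. Comparing its
value with the value at $P$ and using $|v_\delta-u|\le\delta^2$, we find
\[
\frac{|Y-P|^2}{2\delta}\le L_1|Y-P|+2\delta^2 .
\]
Hence $|Y-P|\le(2L_1+1)\delta$ for small $\delta$. Comparing instead with the
point that has the space coordinate of $P$ and the time coordinate of $Y$, we see
that the spatial part of $Y-P$ has length at most $(2L_0+1)\delta$. Wherever
$\lo$ is differentiable, $D\lo(P)=(Y-P)/\delta$. This proves the bounds in (b)
with $L=2L_1+1$. The maximum lies between $u(P)-\delta^2$ and
$u(P)+L_1^2\delta/2+\delta^2$, which proves (a).

Suppose that $u$ is differentiable at $P$, and write $Y=P+\delta Z$. Comparison
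with the point $P+\delta Du(P)$ gives
$Du(P)\cdot Z-|Z|^2/2\ge|Du(P)|^2/2-o(1)$. Thus $Z\to Du(P)$, which completes the
proof of (b).

Equation \eqref{reg} is invariant under translations and under addition of
constants, so $\lo$ is a viscosity subsolution of it in $Q$. By Alexandrov's
theorem $\lo$ is twice differentiable a.e. At such points the subsolution
property reads $\mathcal L\lo\ge G^\sigma(D\lo)$. Let $\lo_\rho$ be
mollifications of $\lo$. Their first and second derivatives converge a.e.\ to
those of $\lo$. By (c), the functions
$\mathcal L\lo_\rho=\divo\nabla\Phi_\delta(\nabla\lo_\rho)$ are bounded from
below uniformly in $\rho$. Integrating against a nonnegative test function and
using Fatou's lemma, we obtain (d).
\end{proof}

\section{The obstacle problem}\label{sec:problem}

We first recall the solution of the parabolic double obstacle problem, in the
form that we need.

\begin{proposition}\label{pr:obstacle}
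Let $\Psi$ be a smooth, uniformly convex function on $\R^n$ with bounded Hessian.
Let $M>0$ and $h\in C^\infty(\overline Q)$. Let $\lo<\up$ be Lipschitz functions
on $\overline Q$ with $|\nabla\lo|,|\nabla\up|\le A$. Suppose that, for some
nonnegative $r_\pm\in L^\infty(Q)$,
\[
M\lo_t+h-\divo\nabla\Psi(\nabla\lo)\le r_-,\qquad
M\up_t+h-\divo\nabla\Psi(\nabla\up)\ge-r_+
\]
in the sense of distributions. Let $w_0$ be $A$-Lipschitz with
$\lo(\cdot,t_1)\le w_0\le\up(\cdot,t_1)$. Then there are $r\in L^\infty(Q)$ and a
function $w$ with $w_t,\nabla^2w\in L^2(Q)$ and $w(\cdot,t_1)=w_0$ such that
\begin{gather}
\divo\nabla\Psi(\nabla w)=Mw_t+h+r,\qquad\lo\le w\le\up,\label{obs1}\\
-r_-\one_{\{w=\lo\}}\le r\le r_+\one_{\{w=\up\}},\label{obs2}\\
|\nabla w|\le A+(t-t_1)\|\nabla h\|_\infty/M .\label{obs3}
\end{gather}
\end{proposition}

\begin{proof}
Let $\vartheta(s)=\min\{1,(1-s)^+\}$ and $0<\e<\min(\up-\lo)$. Consider
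\eqref{obs1} without the constraint, and with
\[
r=r^\e:=-r_-\,\vartheta\Big(\frac{w-\lo}{\e}\Big)
+r_+\,\vartheta\Big(\frac{\up-w}{\e}\Big).
\]
This is a bounded Lipschitz perturbation of the $L^2$ gradient flow of
$\int\Psi(\nabla w)$. It has a solution $w^\e$ with initial data $w_0$ \cite{Br}.
The energy estimate and elliptic regularity bound $w^\e_t$ and $\nabla^2w^\e$ in
$L^2(Q)$ independently of $\e$.

On $\{w^\e<\lo\}$ we have $r^\e=-r_-$. We subtract the equation from the
inequality for $\lo$ and test with $(\lo-w^\e)^+$. By the monotonicity of
$\nabla\Psi$ this gives $w^\e\ge\lo$. In the same way $w^\e\le\up$. Along a
subsequence $w^\e\to w$ and $\nabla w^\e\to\nabla w$ in $L^2(Q)$, and
$(r^\e)^\pm$ converge weakly-$*$. Since
$(r^\e)^-(w^\e-\lo)\le\e r_-$ and $(r^\e)^+(\up-w^\e)\le\e r_+$, we obtain
\eqref{obs1} and \eqref{obs2}.

Let $A(t)$ be the right-hand side of \eqref{obs3}. Fix $y\in\R^n$ and put
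$v(x,t)=w(x+y,t)-w(x,t)-A(t)|y|$. If $v(x,t)>0$, then $w>\lo$ at $(x+y,t)$ and
$w<\up$ at $(x,t)$, because the obstacles are $A$-Lipschitz in space. Hence
$r(x+y,t)\ge0\ge r(x,t)$ a.e.\ on $\{v>0\}$. Testing the difference of the
equations with $v^+$ gives $\frac{d}{dt}\int(v^+)^2\le0$. Thus $v\le0$.
\end{proof}

Put $H:=\divo\nabla\Psi(\nabla w)$. For smooth $X$ and $\zeta$ with compact
support in $Q$, and for $t\in[t_1,t_2]$, we have
\begin{align}
\int_Q\Psi(\nabla w)\divo X-\nabla w\cdot(\nabla X)\nabla\Psi(\nabla w)
&=\int_QH\,X\cdot\nabla w,\label{id1}\\
\int_Q\Psi(\nabla w)\zeta_t-w_t\nabla\Psi(\nabla w)\cdot\nabla\zeta
&=\int_Q\zeta Hw_t,\label{id2}\\
\int_\T\Psi(\nabla w(\cdot,t))+\int_{t_1}^t\!\int_\T Hw_t
&=\int_\T\Psi(\nabla w_0).\label{id3}
\end{align}
For smooth $w$ these follow by integration by parts. They extend by density to
all $w$ with $w_t,\nabla^2w\in L^2(Q)$.

We now specify the data. Fix $M,K>0$ and $g,q\in C^\infty(\overline Q)$. Later
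$g$ will approximate $\Lambda$, $q$ will approximate $u_t$, $M$ will be large and
$K$ small. With the obstacles of Lemma~\ref{le:obstacles}, we take
\begin{gather}
\Psi(p):=\Phi_\delta(p)+\frac{K\delta}{2}|p|^2,\qquad h:=g-Mq,\notag\\
r_-:=(g-a_\delta)^++M|\lo_t-q|+nK,\qquad
r_+:=(b_\delta-g)^++M|\up_t-q|+nK .\label{rpm}
\end{gather}
The functions $r_\pm$ are bounded for each $\delta$, since $\sigma>0$. The
differential inequalities required in Proposition~\ref{pr:obstacle} follow from
Lemma~\ref{le:obstacles}(c) and (d).

\begin{definition}
The \emph{interposed solution} $w=w_\delta$ is the function given by
Proposition~\ref{pr:obstacle} for these data and $w_0=u(\cdot,t_1)$.
\end{definition}

It satisfies
\begin{equation}\label{interposed}
H=g+M(w_t-q)+r,\qquad|w-u|\le C\delta,
\end{equation}
and $|\nabla w|$ is bounded independently of $\delta$. We will also use the fact
that $Dw=D\lo$ a.e.\ on $\{w=\lo\}$ and $Dw=D\up$ a.e.\ on $\{w=\up\}$.

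\section{Strong convergence of the gradients}\label{sec:strong}

The aim of this section is the following result.

\begin{proposition}\label{pr:strong}
For fixed $M,K,g,q$, we have $\nabla w_\delta\to\nabla u$ in $L^1(Q)$ as
$\delta\to0$.
\end{proposition}

We fix a unit vector $e\in\R^n$ and $\e\in(0,1)$, and set
\[
\beta(s):=(s-\e)^+ .
\]
For $0<\theta\le\e$ we use the difference quotient
\[
\partial^\theta\varphi(x,t):=\frac{\varphi(x+y,t)-\varphi(x,t)}{\theta\delta},
\qquad y:=\theta\delta e .
\]
In this section the constants may depend on $M,K,g,q$ and $\e$, but not on
$\delta$ or $\theta$.

\subsection{An estimate at the scale of the gap}

\begin{lemma}\label{le:kato}
For each fixed $\theta\in(0,\e]$,
\begin{equation}\label{small}
\delta\,\|\nabla\beta(\partial^\theta w)\|_{L^2(Q)}\to0\qquad\text{as }\delta\to0 .
\end{equation}
Moreover,
\begin{equation}\label{bounded}
\delta\,\|\nabla\beta(\partial_ew)\|_{L^2(Q)}\le C .
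\end{equation}
\end{lemma}

\begin{proof}
Let $v=\partial^\theta w$, which is bounded independently of $\delta$ and
$\theta$. We apply $\partial^\theta$ to the equation in \eqref{obs1} and test with
$\beta(v)$. Since $\nabla\Phi_\delta$ is monotone,
\[
\partial^\theta\big(\nabla\Psi(\nabla w)\big)\cdot\nabla\beta(v)
\ge K\delta|\nabla\beta(v)|^2 .
\]
The term with the time derivative contributes at most
$\frac M2\int_\T\beta(v(\cdot,t_1))^2\le C$, and the term with $h$ is bounded as
well. After a change of variables in the term with $r$ we get
\begin{equation}\label{kato1}
K\delta\int_Q|\nabla\beta(v)|^2\le C+\frac1{\theta\delta}\int_QJ,\qquad
J(x):=r(x)\big[\beta(v(x))-\beta(v(x-y))\big].
\end{equation}
Here and below we suppress the time variable.

By \eqref{obs2}, $J$ vanishes outside the two contact sets. Let $x$ be a point
of differentiability of $\lo$ at which $w(x)=\lo(x)$ and $-r_-(x)\le r(x)\le0$.
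Because $w\ge\lo$,
\[
v(x)\ge\partial^\theta\lo(x),\qquad v(x-y)\le\partial^\theta\lo(x-y).
\]
Therefore
\begin{equation}\label{kato2}
J(x)\le r_-(x)\big[\beta(\partial^\theta\lo(x-y))-\beta(\partial^\theta\lo(x))\big]^+ .
\end{equation}
The semiconvexity of $\lo$ gives
\begin{equation}\label{kato3}
\partial^\theta\lo(x-y)\le\partial_e\lo(x)+\frac\theta2,\qquad
\partial^\theta\lo(x)\ge\partial_e\lo(x)-\frac\theta2 .
\end{equation}
We distinguish two cases.

If $|\nabla\lo(x)|\le\e/2$, then $\partial^\theta\lo(x-y)\le\e$. Hence the bracket
in \eqref{kato2} is nonpositive and $J(x)\le0$, however large $r_-(x)$ is.

If $|\nabla\lo(x)|>\e/2$, then $|a_\delta(x)|\le C$ by \eqref{G1}, so that
$r_-(x)\le C$. Hence $J(x)\le C\omega_-(x)$, where
\[
\omega_-(x):=\big(\partial^\theta\lo(x-y)-\partial^\theta\lo(x)\big)^+ .
\]

At a point with $w(x)=\up(x)$ we have $0\le r\le r_+$, and in the same way
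\[
J(x)\le r_+(x)\big[\beta(\partial^\theta\up(x))-\beta(\partial^\theta\up(x-y))\big]^+,
\qquad\partial^\theta\up(x)\le\partial_e\up(x)+\frac\theta2 .
\]
The same two cases give $J(x)\le C\omega_+(x)$, where
$\omega_+(x):=(\partial^\theta\up(x)-\partial^\theta\up(x-y))^+$. Multiplying
\eqref{kato1} by $\delta/K$, we arrive at
\begin{equation}\label{kato4}
\delta^2\int_Q|\nabla\beta(\partial^\theta w)|^2
\le C\delta+\frac C\theta\int_Q(\omega_-+\omega_+).
\end{equation}

By Lemma~\ref{le:obstacles}(b), $\partial_e\lo\to\partial_eu$ in $L^1(Q)$. Both
difference quotients in $\omega_-$ are averages of $\partial_e\lo$ over segments
that shrink to a point, so they also converge to $\partial_eu$ in $L^1(Q)$. Thus
$\omega_-\to0$ in $L^1(Q)$, and likewise $\omega_+\to0$. This proves
\eqref{small}.

On the other hand, $\omega_\pm\le\theta$ by \eqref{kato3} and its analogue for
$\up$. So the right-hand side of \eqref{kato4} is bounded independently of
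$\theta$. Letting $\theta\to0$ for fixed $\delta$ gives \eqref{bounded}.
\end{proof}

\subsection{Averaging}

Lemma~\ref{le:kato} controls only the truncated derivatives. The following
elementary lemma shows that this is enough to commute truncation with averaging.

\begin{lemma}\label{le:average}
Let $|v|\le A$ in $Q$ and $\nabla\beta(v)\in L^1(Q)$. Let $\pi$ be a probability
measure on $\overline B_\rho\subset\R^n$, and put
$\bar v(x,t)=\int v(x+z,t)\,d\pi(z)$ and
$\Xi=\rho\|\nabla\beta(v)\|_{L^1(Q)}$. Then
\[
\|\beta(v)-\beta(\bar v)\|_{L^1(Q)}\le\Xi+\big(2(A+1)|Q|\,\Xi\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let
\[
c(x)=\int\beta(v(x+z))\,d\pi(z),\qquad d(x)=\int|\beta(v(x+z))-c(x)|\,d\pi(z).
\]
Then $\|\beta(v)-c\|_{L^1}\le\Xi$ and $\|d\|_{L^1}\le2\Xi$. We have
\[
\bar v(x)-\e=c(x)-\int(\e-v(x+z))^+\,d\pi(z).
\]
The last integrand is at most $A+1$, and it vanishes unless $\beta(v(x+z))=0$. If
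$c(x)>0$, the set of such $z$ has measure at most $d(x)/c(x)$. Therefore
\[
0\le c-\beta(\bar v)\le\min\{c,(A+1)d/c\}\le\big((A+1)d\big)^{1/2}.
\]
If $c(x)=0$, then $\beta(\bar v(x))=0$. The Cauchy--Schwarz inequality finishes
the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:strong}]
The function $\partial^\theta w$ is the average of $\partial_ew$ over a segment
of length $\theta\delta$. By \eqref{bounded} and Lemma~\ref{le:average},
\[
\|\beta(\partial_ew)-\beta(\partial^\theta w)\|_{L^1(Q)}\le C\theta^{1/2}.
\]
Fix $N\ge1$ and let $\mathcal A$ denote the average over spatial balls of radius
$N\delta$. By \eqref{small} and Lemma~\ref{le:average},
\[
\|\beta(\partial^\theta w)-\beta(\mathcal A\partial^\theta w)\|_{L^1(Q)}\to0
\qquad\text{as }\delta\to0 .
\]
Since $|w-u|\le C\delta$, we have
$|\mathcal A\partial^\theta(w-u)|\le\|\nabla\mathcal A(w-u)\|_\infty\le C/N$.
Finally, $\mathcal A\partial^\theta u\to\partial_eu$ in $L^1(Q)$. Altogether,
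\[
\limsup_{\delta\to0}\|\beta(\partial_ew)-\beta(\partial_eu)\|_{L^1(Q)}
\le C\theta^{1/2}+C/N .
\]
As $\theta$ and $N$ are arbitrary, $(\partial_ew-\e)^+\to(\partial_eu-\e)^+$ in
$L^1(Q)$. This holds for every $\e\in(0,1)$ and for both $e$ and $-e$. Hence
$\partial_ew\to\partial_eu$ in $L^1(Q)$.
\end{proof}

\section{The Cahn--Hoffman field of the solution}\label{sec:CH}

In this section we prove Theorem~\ref{th:pde}. The energy estimates rest on the
following consequence of \eqref{obs2}:
\begin{equation}\label{work}
(rw_t)^-\le r_-(\lo_t)^++r_+(\up_t)^-\qquad\text{a.e. in }Q .
\end{equation}
By \eqref{G2}, $a_\delta\ge-C_0$ where $\lo_t>0$, and $b_\delta\le C_0$ where
$\up_t<0$. Thus the unbounded part of the contact force does not appear on the
right-hand side of \eqref{work}.

\subsection{The energy near the initial time}

\begin{lemma}\label{le:initial}
We have $\E(t)\le\E(0)+Ct$ for $0<t<T$.
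\end{lemma}

\begin{proof}
Let $0<s<t$ and $\rho=\|u(\cdot,s)-u_0\|_\infty$. Take $t_1=s$ and $t_2=t$. We
apply Proposition~\ref{pr:obstacle} with the obstacles $\lo-\rho$ and $\up+\rho$,
the initial data $w_0=u_0$, and the data \eqref{rpm} for $g=q=0$ and
$M=K=\delta$. Then $|\nabla w|\le2L_0+1$ and $Hw_t\ge-(rw_t)^-$, and \eqref{work}
still holds.

Where $\lo_t>0$ and $a_\delta<0$, we have $|a_\delta|\le C_0$. By \eqref{G1} and
Lemma~\ref{le:obstacles}(b), $\lo_t$ is then bounded in terms of $C_0$ and $L_0$
only. Hence
\[
r_-(\lo_t)^+\le C+\delta L(L+n),
\]
with $C$ independent of $s$. The same bound holds for $r_+(\up_t)^-$. By
\eqref{id3},
\[
\limsup_{\delta\to0}\int_\T\gamma(\nabla w(\cdot,t))\le\E(0)+Ct,
\]
while $\limsup_{\delta\to0}\|w(\cdot,t)-u(\cdot,t)\|_\infty\le\rho$. We let
$s\to0$, so that $\rho\to0$, and use the lower semicontinuity of the energy.
\end{proof}

\subsection{The energy inequality}

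We return to arbitrary $0<t_1<t_2<T$. For $R\ge C_0$ let
$\Lambda_R:=\max\{-R,\min\{\Lambda,R\}\}$. By \eqref{G2} and \eqref{Lambda},
$\Lambda_Ru_t\ge-C_0L$ in $Q$, and $\Lambda_Ru_t$ increases to $\Lambda u_t$ as
$R\to\infty$. We set $M:=R$, and choose $K>0$ and smooth $g,q$ such that
\begin{equation}\label{choice}
|g|\le R,\qquad|q|\le L,\qquad
\int_Q\big(|g-\Lambda_R|+M|q-u_t|+nK\big)\le\frac1R .
\end{equation}
Let $w$ be the corresponding interposed solution. We always let $\delta\to0$
first and $R\to\infty$ afterwards.

\begin{lemma}\label{le:energy}
For fixed $R$, we have $w_t\rightharpoonup u_t$ in $L^2(Q)$ and
\begin{equation}\label{en1}
\limsup_{\delta\to0}\int_Q(rw_t)^-\le\frac{2L}R,\qquad
\limsup_{\delta\to0}\|w_t-u_t\|_{L^2(Q)}\le\frac C{\sqrt R},
\end{equation}
with $C$ independent of $R$. Furthermore, $u_t=0$ a.e.\ on $\{\nabla u=0\}$, and
\eqref{energy} holds for these $t_1,t_2$.
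\end{lemma}

\begin{proof}
By \eqref{rpm} and the remark after \eqref{work}, the function $r_-(\lo_t)^+$ is
bounded independently of $\delta$. It tends to $0$ a.e.\ on $\{u_t\le0\}$. On
$\{u_t>0\}$ we have $a_\delta\to\Lambda\ge\Lambda_R$ a.e., so its limit is at most
\[
L\big(|g-\Lambda_R|+M|q-u_t|+nK\big).
\]
The term $r_+(\up_t)^-$ is treated in the same way, using $\Lambda\le\Lambda_R$ on
$\{u_t<0\}$. The first bound in \eqref{en1} now follows from \eqref{work},
\eqref{choice} and dominated convergence.

By \eqref{interposed},
\begin{equation}\label{Hwt}
Hw_t=gw_t+M(w_t-q)^2+Mq(w_t-q)+rw_t .
\end{equation}
We insert this into \eqref{id3} with $t=t_2$. First, it follows that $w_t$ is
bounded in $L^2(Q)$. Since $w\to u$ uniformly, $w_t\rightharpoonup u_t$. Next, by
\eqref{choice} and the lower semicontinuity of the energy at time $t_2$,
\begin{equation}\label{en2}
\E(t_2)+\int_Q\Lambda_Ru_t+M\limsup_{\delta\to0}\|w_t-q\|^2_{L^2(Q)}
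\le\E(t_1)+\frac{4L}R .
\end{equation}
We have $\Lambda_Ru_t\ge-C_0L$, $M=R$ and $\|q-u_t\|_{L^2}^2\le2L/R^2$. Hence
\eqref{en2} gives the second bound in \eqref{en1}.

Finally we let $R\to\infty$ in \eqref{en2}. By monotone convergence we obtain
\eqref{energy}. In particular $\Lambda u_t$ is integrable on $Q$. Since
$\Lambda u_t=+\infty$ on $\{\nabla u=0,\ u_t\ne0\}$, this set is null.
\end{proof}

It follows that $\Lambda$ is finite a.e.\ and that $u_t=F(\nabla u,\Lambda)$ a.e.
By \eqref{G1}, $|\nabla u||\Lambda|$ is bounded on $Q$.

\subsection{Passage to the limit}

We can now show that the contact force is negligible in the first variation.

\begin{lemma}\label{le:force}
We have
\[
\limsup_{\delta\to0}\int_Q|r||\nabla w|\le
\omega(R):=\frac{2L}R+2\int_Q|\nabla u||\Lambda-\Lambda_R|,
\]
and $\omega(R)\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{obs2}, $|r||\nabla w|\le r_-|\nabla\lo|+r_+|\nabla\up|$ a.e. By
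\eqref{G1},
\[
|a_\delta||\nabla\lo|\le C_0(|\nabla\lo|+|\lo_t|).
\]
Hence $r_-|\nabla\lo|$ is bounded independently of $\delta$. It tends to $0$ a.e.\
on $\{\nabla u=0\}$, because $u_t=0$ a.e.\ there. On $\{\nabla u\ne0\}$ its limit
is at most $|\nabla u|(|g-\Lambda|+M|q-u_t|+nK)$. The same is true of
$r_+|\nabla\up|$. The estimate follows from \eqref{choice} and dominated
convergence. Dominated convergence also gives $\omega(R)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pde}]
Fix $R$. The gradients $\nabla w$ are uniformly bounded. By
Proposition~\ref{pr:strong} they converge to $\nabla u$ in $L^2(Q)$, and
$\Psi(\nabla w)\to\gamma(\nabla u)$ in $L^1(Q)$. We have
$|\nabla\Psi(\nabla w)|\le C+o(1)$ with $C$ depending only on $\gamma$. Along a
subsequence, $\nabla\Psi(\nabla w)$ converges weakly-$*$ in $L^\infty(Q)$ to a
field $\xi_R$. For each $p\in\R^n$ we can pass to the limit in
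\[
\Psi(p)\ge\Psi(\nabla w)+\nabla\Psi(\nabla w)\cdot(p-\nabla w).
\]
This shows that $\xi_R\in\partial\gamma(\nabla u)$ a.e.

Consider \eqref{id1}. By \eqref{interposed},
\[
H\nabla w=\big(g+M(w_t-q)\big)\nabla w+r\nabla w .
\]
The first term converges weakly to $(g+M(u_t-q))\nabla u$, and the second is
estimated in Lemma~\ref{le:force}. By \eqref{choice} we obtain
\begin{equation}\label{lim1}
\Big|\int_Q\gamma(\nabla u)\divo X-\nabla u\cdot(\nabla X)\xi_R
-\Lambda\,X\cdot\nabla u\Big|\le2\omega(R)\|X\|_\infty .
\end{equation}

Next consider \eqref{id2} with $\zeta\ge0$. On its left-hand side we replace
$w_t$ by $u_t$, at the cost of an error that is controlled by \eqref{en1}. On its
right-hand side we use \eqref{Hwt}, drop the square, and use \eqref{en1} and
\eqref{choice}. This gives
\begin{equation}\label{lim2}
\int_Q\gamma(\nabla u)\zeta_t-u_t\,\xi_R\cdot\nabla\zeta
\ge\int_Q\zeta\Lambda_Ru_t-\frac{C_\zeta}{\sqrt R}.
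\end{equation}

Now let $R\to\infty$ along a sequence for which $\xi_R$ converges weakly-$*$ to
some $\xi$. The sets $\partial\gamma(\nabla u)$ are closed and convex, so
$\xi\in\partial\gamma(\nabla u)$ a.e. In the limit, \eqref{lim1} and \eqref{lim2}
become \eqref{stress} and \eqref{brakke} in $Q$.

We may set $\xi=0$ on $\{\nabla u=0\}$, since $0\in\partial\gamma(0)$ and $Du=0$
a.e.\ on this set. All terms are then supported in a ball inside the period cell,
so \eqref{stress} and \eqref{brakke} hold in $\R^n\times(t_1,t_2)$. The function
$\Lambda$ is given by \eqref{Lambda} and does not depend on $t_1,t_2,T$. Letting
$t_1\to0$ and $t_2,T\to\infty$, and taking one more weak-$*$ limit of the fields,
we obtain $\xi$ on all of $\R^n\times(0,\infty)$.

By (F2), $\Lambda u_t\ge|\nabla u|(c\Lambda^2-C)$. We have proved \eqref{energy}
for $t_1>0$. Letting $t_1\to0$ and using Lemma~\ref{le:initial}, we get
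\eqref{energy} for $t_1=0$, as well as
$|\nabla u|\Lambda^2\in L^1(\R^n\times(0,T))$.
\end{proof}

\section{Motion of the level sets}\label{sec:levels}

It remains to localize \eqref{stress} and \eqref{brakke} to single levels. This
is possible because $\xi\cdot\nabla u=\gamma(\nabla u)$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By (F2) and Theorem~\ref{th:pde}, $u_t\in L^2(\R^n\times(0,T))$ for all $T$. By
Lemma~\ref{le:initial}, $\limsup_{t\to0}\E(t)\le\E(0)$. On the other hand, the
energy in each open set is lower semicontinuous as $t\to0$. Hence
\begin{equation}\label{trace}
\gamma(\nabla u(\cdot,t))\,dx\rightharpoonup\gamma(\nabla u_0)\,dx
\quad\text{as measures when }t\to0 .
\end{equation}

All terms in \eqref{stress} and \eqref{brakke} are locally integrable, and those
that are differentiated are locally bounded. So we may use Lipschitz test
functions with compact support in $\R^n\times(0,\infty)$. Let
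$\vartheta\in C_c^\infty(\R)$ be nonnegative. We test \eqref{stress} with
$\vartheta(u)X$. The terms that contain $\vartheta'$ add up to
\[
\vartheta'(u)(X\cdot\nabla u)\big(\gamma(\nabla u)-\xi\cdot\nabla u\big)=0,
\]
and therefore
\begin{equation}\label{sl1}
\iint\vartheta(u)\big(\gamma(\nabla u)\divo X-\nabla u\cdot(\nabla X)\xi
-\Lambda X\cdot\nabla u\big)=0 .
\end{equation}
Next we test \eqref{brakke} with $\vartheta(u)\zeta\chi(t)$, where $\zeta\ge0$
and $\chi$ is a nondecreasing cutoff that vanishes near $t=0$. The terms with
$\vartheta'$ cancel for the same reason. Letting $\chi\to1$ and using
\eqref{trace}, we obtain
\begin{equation}\label{sl2}
\int\vartheta(u_0)\gamma(\nabla u_0)\zeta(\cdot,0)
+\iint\vartheta(u)\big(\gamma(\nabla u)\zeta_t-u_t\,\xi\cdot\nabla\zeta
-\Lambda u_t\zeta\big)\ge0 .
\end{equation}
Finally, put $\Theta(s)=\int_s^\infty\vartheta$. The chain rule gives, for $\zeta$
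of either sign,
\begin{equation}\label{sl3}
\int\Theta(u_0)\zeta(\cdot,0)+\iint\big(\Theta(u)\zeta_t-\vartheta(u)u_t\zeta\big)=0 .
\end{equation}

On $\{\nabla u\ne0\}$ we define
\[
\nu=\frac{\nabla u}{|\nabla u|},\qquad V=-\frac{u_t}{|\nabla u|},\qquad
\kappa=-\Lambda .
\]
Then $\xi\in\partial\gamma(\nu)$ and $V=f(\nu,\kappa)$ a.e.\ on this set, by
\eqref{pointwise}. Since $u_t=0$ a.e.\ on $\{\nabla u=0\}$, we have
$u_t=-V|\nabla u|$ a.e.\ in $\R^n\times(0,\infty)$.

Let $\mu_\ell$ be the measure $\mu$ associated with the sets $E_\ell(t)$. By the
coarea formula,
\[
\int\mu_\ell\,d\ell=|\nabla u|\,dx\,dt .
\]
Moreover, for a.e.\ $\ell$ the measure $\mu_\ell$ is concentrated on
$\{u=\ell\}$, and $\nu$ is the outer normal of $E_\ell(t)$ $\mu_\ell$-a.e. The
same statements hold for $u_0$. Therefore, for a.e.\ $\ell$, the pointwise
conditions in Definition~\ref{def:weak} hold $\mu_\ell$-a.e., and $V$ and $\kappa$
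are square integrable on bounded time intervals.

Now note that $\Theta(u)=\int\vartheta(\ell)\one_{\{u<\ell\}}\,d\ell$. Thus
\eqref{sl3}, \eqref{sl1} and \eqref{sl2} are the integrals, with respect to
$\vartheta(\ell)\,d\ell$, of the relations in (i), (ii) and (iv) of
Definition~\ref{def:weak} for $E_\ell$. As $\vartheta\ge0$ is arbitrary, these
relations hold for a.e.\ $\ell$ when the test function is fixed. Using countable
dense families of test functions, we conclude that for a.e.\ $\ell$ they hold for
all test functions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:star}]
Let $0<s<1$. For a regular anisotropy $\gamma_k$, the function
$\min\{u_k(sx,s^2t)/s,2\}$ is a solution of \eqref{P} with initial data $u_0$,
because $f$ is linear in $\lambda$. It therefore equals $u_k(x,t)$. The same
identity holds for the limit $u$, and it implies $E_s(s^2t)=sE_1(t)$. By
Theorem~\ref{th:main} we can choose $s$ so that $E_s$ moves by \eqref{law} in the
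weak sense. For linear $f$, Definition~\ref{def:weak} is invariant under
parabolic scaling. Hence $E_1$ has the same property.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:minimal}]
Almost every $t>0$ is a Lebesgue point of $t\mapsto\int\Lambda u_t\,dx$ such that
$u$ is differentiable at $(x,t)$ for a.e.\ $x$. Fix such a time and a field $z$ as
in the statement. For $\tau>0$, the function $u(\cdot,t+\tau)-u(\cdot,t)$ is
Lipschitz and has compact support. By the convexity of $\gamma$ and
\eqref{energy},
\[
-\int\big(u(\cdot,t+\tau)-u(\cdot,t)\big)\divo z\,dx\le\E(t+\tau)-\E(t)
\le-\int_t^{t+\tau}\!\!\int\Lambda u_t\,dx\,ds .
\]
We divide by $\tau$ and let $\tau\to0$. By Lemma~\ref{le:bounds}(c) and dominated
convergence we obtain the first assertion. If $f=m(\nu)\lambda$, then
$u_t=m(\nabla u)\Lambda$, and the second assertion follows from the
Cauchy--Schwarz inequality.
\end{proof}

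\end{document}
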